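\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{alg}[thm]{Algorithm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\chitop}{\chi_4^{\mathrm{top}}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\St}{St}

\title[Four-ball Euler characteristic of alternating links]{No algorithm for the topological four-ball Euler characteristic of prime alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Isotopy of links given by alternating diagrams can be decided in polynomial time. We show that this tractability breaks down in dimension four. No algorithm computes the topological four-ball Euler characteristic of a hyperbolic alternating link from a connected prime reduced alternating diagram, even up to a bounded additive error. The main construction turns a question about planar surfaces bounded by an arbitrary link into a question about such a diagram. It also works in the smooth category, and in both categories it reduces sliceness of arbitrary knots to the alternating problem in polynomial time. The proof combines this construction with topological surgery, signatures of finite covers, and the word problem.
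\end{abstract}

\maketitle

\section{Introduction}

Many questions about a link become easy once an alternating diagram is available. Such a diagram shows whether the link is split, prime or hyperbolic \cite{Menasco}, and it gives the maximal Euler characteristic of a Seifert surface \cite{Crowell}. Building on the flyping theorem \cite{MT}, Haider and Tsvietkova proved that one can decide in polynomial time whether two alternating diagrams represent isotopic links \cite{HT}.

It is natural to ask how far this goes. In dimension four, links are compared through the surfaces they cobound. For an oriented link $L\subset S^3$, let $\chi_4(L)$ be the largest Euler characteristic of an oriented surface in $B^4$ that has boundary $L$ and no closed components. There is a smooth version and a locally flat version, and we write $\chitop$ when only the latter is meant. A knot is slice exactly when $\chi_4=1$. We study the following problem, whose input diagrams are those of the main algorithm in \cite{HT}.

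\vspace{0.08in}
\textsc{alternating four-ball euler characteristic.} \textit{Given an integer $k$ and an oriented connected prime reduced alternating diagram of a link $L$, is $\chi_4(L)\geq k$?}
\vspace{0.08in}

For unrestricted diagrams, de Mesmay, Rieck, Sedgwick and Tancer showed that computing $\chi_4$ is NP-hard, and noted that it was not known to be computable \cite{MRST}. Related hardness results are due to Koenig and Tsvietkova \cite{KoTs}. Decidability of sliceness is open as well \cite{Manolescu}. For alternating links there have been reasons for optimism. Lisca determined the smoothly slice two-bridge knots \cite{Lisca}, and lattices read off an alternating diagram give both strong obstructions and an effective search for ribbon disks \cite{GO, OS}. Our main result is negative.

\begin{thm}\label{main}
In the topological category, \textsc{alternating four-ball euler characteristic} is undecidable, even for hyperbolic links. Moreover, for no constant $t$ is there an algorithm that computes $\chitop$ from such a diagram with error at most $t$.
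\end{thm}

The usual way to place group theory inside a link is to form satellites, and this is unavailable for prime alternating links. One can add components to make any diagram alternating \cite{Blair}. However, the new components must bound surfaces too, and their unknown contribution to $\chi_4$ can hide the information in the original link. Our main task is to add components whose contribution is under control.

Let $\cP$ be a partition of the components of $L$ into \textit{classes}. A \textit{planar system} for $(L,\cP)$ is a family of disjoint connected oriented surfaces of genus zero in $B^4$, one bounded by each class.

\begin{thm}\label{reduction}
There is an algorithm that takes a diagram of an oriented link $L$, a partition $\cP$ and an integer $t\geq0$, and returns an integer $k$ and a connected prime reduced alternating diagram of an oriented hyperbolic link $A$. In both the smooth and the topological category:
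\begin{enumerate}
\item if $(L,\cP)$ has a planar system, then $\chi_4(A)\geq k$;
\item otherwise $\chi_4(A)<k-2t$.
\end{enumerate}
The running time is polynomial when $t$ and the number of components of $L$ are fixed.
\end{thm}

Taking $L$ to be a knot shows that sliceness of \textit{arbitrary} knots reduces in polynomial time to \textsc{alternating four-ball euler characteristic}, in either category.

We note the limits of these results. The links $A$ have many components, so we obtain nothing about the four-genus of alternating knots. In the smooth category we prove the reduction but not undecidability. We also do not settle whether sliceness or ordinary concordance is decidable.

Section \ref{pre} collects the background. In Section \ref{planar} we show that the existence of a locally flat planar system is undecidable (Proposition \ref{undec}). Section \ref{algorithm} gives the construction of $A$, which is justified in Theorem \ref{algworks}. In Section \ref{complexity} we bound its running time and deduce Theorems \ref{main} and \ref{reduction}.

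\section{Acknowledgements}

Several ideas below come from earlier work. Lemma \ref{null} is a version for surfaces of a theorem of Cochran, Friedl and Teichner on slice links \cite{CFT}. Choosing an infecting knot that overwhelms the Cheeger--Gromov bound is an idea of Cochran and Teichner \cite{CT}. The lifting argument in Proposition \ref{undec} is a form of Stallings' theorem \cite{Stallings}.

Lemma \ref{group} uses Mihailova's construction \cite{Mihailova}. Undecidability phenomena in finite nilpotent groups go back to Kharlampovich \cite{Kharlampovich}, and congruence subgroups of Steinberg groups also serve as a source of finite $2$-groups in \cite{OpenAI}.

Making a diagram alternating by adding unknots is due to Blair \cite{Blair}, and encircled tangles appear in Thistlethwaite's work \cite{Thistlethwaite}.

\section{Preliminaries: diagrams, surfaces, and signatures}\label{pre}

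Links and surfaces are oriented. Surfaces in $B^4$ are compact and properly embedded, and have no closed components. Locally flat surfaces have normal bundles \cite[Section 9.3]{FQ}.

\subsection{Diagrams.}\label{diagrams}
A connected diagram in $S^2$ is \textit{prime} if every simple closed curve that meets it transversally in two points, away from the crossings, has no crossings on one of its sides. For a diagram with at least two crossings, this says that its checkerboard graphs have no loops and no cut vertices. Such a diagram is reduced. If it is also alternating and has more than two components, then its link is hyperbolic \cite{Menasco}.

View an oriented crossing of sign $\varepsilon$ as the two-string braid $\tau^{\varepsilon}$, with both strands pointing up. For odd $\ell>0$, to \textit{twist the crossing to length $\ell$} is to replace it by $\tau^{\varepsilon\ell}$. This does not change how the four ends are connected, and it keeps an alternating diagram alternating. It replaces an edge of a checkerboard graph by a path or by parallel edges, so it preserves primeness for diagrams with at least two crossings.

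\subsection{Signatures of links.}\label{signatures}
We use these properties of the signature $\sigma$ \cite{Murasugi}. It is additive under split union, and an oriented band move changes it by at most $1$. In particular, $|\sigma|$ is at most the number of crossings in any diagram. For $m\geq1$, the closure of $\tau^{2m\varepsilon}$ has signature $\varepsilon(1-2m)$.

If $S\subset B^4$ is connected and locally flat, then by \cite{KT, CNT}
\begin{equation}\label{MTineq}
|\sigma(\partial S)|\leq 1-\chi(S).
\end{equation}

Inserting $\tau^{2m\varepsilon}$ into a link amounts to taking the split union with its closure and making two band moves. Therefore twisting a crossing of sign $\varepsilon$ to length $2m+1$ changes $\sigma$ by $-2m\varepsilon$, up to an error of at most $3$.

\subsection{Infection.}
Let $\eta=\eta_0\cup\dots\cup\eta_h$ be an unlink disjoint from a link $L$, and let $J$ be a knot. Replace a neighborhood of each $\eta_i$ by the exterior of $J$, matching the longitude of $\eta_i$ with the meridian of $J$, and the meridian of $\eta_i$ with the longitude of $J$. The ambient manifold is again $S^3$, and $L$ becomes the \textit{infected} link $L(\eta,J)$. A diagram of it is obtained by tying the strands that pass through each $\eta_i$ into $J$.

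Collapsing the exteriors of $J$ back to solid tori gives a map between the link exteriors. This map is the identity on the boundary, is onto on $\pi_1$, and is an isomorphism on homology. So linking numbers and zero framings are preserved.

\subsection{Signatures of finite covers.}
Let $M$ be a closed oriented $3$-manifold and let $\varphi\colon\pi_1M\to Q$ be a homomorphism to a finite group. Suppose $M=\partial W$ for a compact oriented topological $4$-manifold over which $\varphi$ extends, and let $W_\varphi$ be the associated cover of degree $|Q|$. Then the Cheeger--Gromov invariant is
\[
\rho(M,\varphi)=\frac{\sign W_\varphi}{|Q|}-\sign W;
\]
see \cite[Section 2]{Cha}. We need two facts.

\begin{itemize}
\item[(R1)] There is a constant $C_M$ with $|\rho(M,\varphi)|\leq C_M$ for all $Q$ and $\varphi$ \cite{CG, Cha}.

\item[(R2)] Suppose $M$ is obtained from $M_0$ by infection by $J$ along curves $\eta_i$, and $\varphi$ is pulled back from $\varphi_0\colon\pi_1M_0\to Q$ by the collapsing map. If $d_i$ is the order of $\varphi_0(\eta_i)$, then
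\[
\rho(M,\varphi)-\rho(M_0,\varphi_0)=\sum_i\frac1{d_i}\sum_{\omega^{d_i}=1}\sigma_J(\omega).
\]
Here $\sigma_J$ is the Levine--Tristram signature function; see \cite[Lemma 2.3]{CHL} and \cite[Section 8]{ChaOrr}. The overall sign depends on conventions and will not matter.
\end{itemize}

\subsection{Topological surgery.}\label{surgery}
A \textit{transverse pair} consists of two copies of $S^2\times D^2$ plumbed at one point. An immersion into $W$ is \textit{$\pi_1$-null} if all loops in its image are null-homotopic in $W$.

We use \cite[Theorem 6.1]{FQ}; see also \cite{Krushkal}. Suppose that a union of transverse pairs has a $\pi_1$-null immersion into a compact $4$-manifold $W$, and that all intersection and self-intersection numbers vanish apart from the plumbing points. Then $W$ is $s$-cobordant rel boundary to a manifold in which the pairs are disjointly embedded. There is no hypothesis on $\pi_1W$.

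\section{An undecidable problem about planar systems}\label{planar}

Fix disjoint recursively enumerable sets $Y,N\subset\mathbb N$ such that no recursive set contains $Y$ and misses $N$.

\begin{lemma}\label{group}
There is a group $\Pi$ with a finite presentation in which every relator is a commutator $[x,\ell]$ of a generator $x$ and a word $\ell$, and there is a computable sequence of words $v_n$, such that:
\begin{enumerate}
\item if $n\in Y$, then $v_n=1$ in $\Pi$;
\item if $n\in N$, then $v_n$ has nontrivial image under some homomorphism from $\Pi$ to a finite $2$-group.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a deterministic Turing machine that on input $n$ halts in state $q_Y$ if $n\in Y$, and in state $q_N$ if $n\in N$. Post's encoding of its configurations \cite{Post} gives finitely many rewriting rules $u\to u'$ over a finite alphabet, with the following properties. Each of $u,u'$ contains exactly one state letter, and $|u|\leq|u'|$. To a word with exactly one state letter, at most one rule applies, and none applies if that letter is $q_Y$ or $q_N$. Let $u_n$ encode the initial configuration on input $n$.

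Let $R$ be the unital $\F_2$-algebra generated by the alphabet, with the relations $u=u'$ and $q_Y=0$. Let $I$ be the ideal generated by the letters, so that $R/I=\F_2$. If $n\in Y$, then $u_n=0$ in $R$.

If $n\in N$, then $u_n$ rewrites to a terminal word $z$ containing $q_N$. By determinism, the words obtainable from $u_n$ by applying rules in both directions are exactly the words that rewrite to $z$. They have length at most $|z|$ and do not contain $q_Y$. The indicator function of this set of words therefore defines a linear functional on the finite algebra $R/I^{|z|+1}$. Hence $u_n\neq0$ in that algebra.

The Steinberg group $\St_m$ of a finitely presented ring is finitely presented for $m\geq4$ \cite{KM}. So the kernel $G$ of $\St_5(R)\to SL_5(\F_2)$, which has finite index, is finitely presented. Write
\[
G=\langle z_1,\dots,z_d\mid r_1,\dots,r_e\rangle .
\]
The Steinberg relations $x_{ik}(uv)=[x_{ij}(u),x_{jk}(v)]$ and Reidemeister--Schreier rewriting compute a word $w_n$ in the $z_i$ that represents $x_{12}(u_n)$. If $n\in Y$, then $w_n=1$. If $n\in N$, then $G$ maps to the finite $2$-group $Q=1+M_5(I/I^{|z|+1})$, and the image of $w_n$ is nontrivial.

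Now put
\[
\Pi=\langle a_1,\dots,a_d,b_1,\dots,b_d,s\mid [a_i,b_j],\ [s,a_ib_i],\ [s,r_l(a)]\rangle,\qquad v_n=[s,w_n(a)].
\]
Conjugation by $a_ib_i$ acts on words in the $a_j$ as conjugation by $a_i$. So if $w_n=1$ in $G$, then $w_n(a)$ lies in the subgroup generated by the $a_ib_i$ and the $r_l(a)$. This proves (1).

For (2), let $\Pi$ act on $Q\times\Z/2$ as follows. The generator $a_i$ multiplies the first coordinate by $z_i$ on the left, and $b_i$ multiplies it by $z_i^{-1}$ on the right. The generator $s$ exchanges $(1,0)$ with $(1,1)$ and fixes all other points. The relations hold, and the image of $\Pi$ is a quotient of a subgroup of the $2$-group $(\Z/2)^Q\rtimes(Q\times Q)$. Since $w_n(a)$ moves $1\in Q$, it does not commute with $s$.
\end{proof}

\begin{lemma}\label{null}
Let $L$ bound a locally flat surface $F\subset B^4$ with exterior $W$. Suppose that every $\eta_i$ is null-homotopic in $W$ and that $J$ has Arf invariant zero. Then $L(\eta,J)$ bounds a locally flat copy of $F$, with the same correspondence between boundary circles and link components.
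\end{lemma}

\begin{proof}
Since the Arf invariant vanishes, the zero surgery on $J$ bounds a spin $4$-manifold $V$ over which the map to $S^1$ extends. After surgery on circles, $\pi_1V=\Z$ is generated by the meridian of $J$. The map $H_1(\partial V)\to H_1(V)$ is an isomorphism, so the intersection form of $V$ is unimodular, and it is even. After connected sum with copies of the $\pm E_8$ manifold, it is a sum of hyperbolic forms.

As $H_2(\Z)=0$, a hyperbolic basis is represented by immersed spheres. Add local kinks so that each sphere has signed double point count zero. The spheres are then framed, and they form immersed transverse pairs.

For each $i$, attach a copy $V_i$ of $V$ to $B^4$ by identifying the surgery solid torus in $\partial V_i$ with a neighborhood of $\eta_i$. Call the result $X$. Its boundary is the infected $3$-sphere, and $F\subset X$ has boundary $L(\eta,J)$. The solid torus carries $\pi_1V_i$, so $X$ is simply connected and $H_2(X)=\bigoplus H_2(V_i)$.

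The exterior of $F$ in $X$ is $W^+=W\cup\bigcup V_i$. By hypothesis each $\pi_1V_i$ maps trivially to $\pi_1W^+$. So the transverse pairs are $\pi_1$-null in $W^+$, and their equivariant intersection numbers agree with the integral ones. By Subsection \ref{surgery}, we may replace $W^+$ by an $s$-cobordant manifold in which the pairs are disjointly embedded. This does not change the homotopy type or the boundary of $X$.

Each embedded pair is a punctured $S^2\times S^2$ disjoint from $F$. Replace it by a ball. We obtain a simply connected manifold with boundary $S^3$ and $H_2=0$ that still contains $F$. By Freedman's theorem it is homeomorphic to $B^4$ \cite{FQ}.
\end{proof}

\begin{proposition}\label{undec}
There is a computable sequence of links $L_n$ with a fixed number of components and a fixed partition $\cP$, such that $(L_n,\cP)$ has a locally flat planar system if $n\in Y$, and has none if $n\in N$.
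\end{proposition}

\begin{proof}
Start with trivial disks in $B^4$, one for each generator of $\Pi$. For each relator $[x,\ell]$, attach an oriented band that runs from the disk of $x$ to itself along the word $\ell$. Put the two ends of each band next to each other on the boundary of the disk. We obtain a ribbon surface $F_*$ with planar components. Let $L_*$ be its boundary, $\cP$ the induced partition, and $\mu_*$ the number of components of $L_*$.

The exterior $W_*$ of $F_*$ has a $1$-handle for each disk and a $2$-handle for each band, so $\pi_1W_*=\Pi$. As for any ribbon surface, $\pi_1(S^3\setminus L_*)\to\Pi$ is onto. Since $\Pi$ is finitely presented, the kernel is normally generated by finitely many curves $\eta_1,\dots,\eta_h$. Put $M_*=\partial W_*$. Let $J$ be the connected sum of $T$ right-handed trefoils, where $T$ is even and $T>C_{M_*}+2\mu_*$. None of these choices depends on $n$.

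Given $n$, draw a curve $\eta_0$ in $S^3\setminus L_*$ that maps to $v_n$. Change crossings among $\eta_0,\dots,\eta_h$ so that they form an unlink $\eta$. This preserves their free homotopy classes in $S^3\setminus L_*$. Set $L_n=L_*(\eta,J)$. If $n\in Y$, all the $\eta_i$ are null-homotopic in $W_*$, and Lemma \ref{null} gives a planar system.

Now suppose that $(L_n,\cP)$ has a planar system $F$. Let $W$ be the exterior of $F$ and $E$ the exterior of $L_n$. Let $\theta\colon\pi_1E\to\Pi$ be the surjection induced by the collapsing map.

By the Mayer--Vietoris sequence, $H_1(W)$ is free on the meridians of the components of $F$, and $H_2(W)\cong H_2(F\times S^1)$. Since $F$ is planar, $H_2(W)$ is generated by the boundary tori of $E$. Therefore
\begin{equation}\label{H2}
\dim H_2(W;\F_2)\leq\mu_*,\qquad H^2(W;\F_2)\to H^2(E;\F_2)\ \text{ is injective.}
\end{equation}

We also need to identify $\partial W$. A trivialization of the normal bundle of a component of $F$ frames its boundary circles. The sum of these framings is determined by their linking numbers, since the surface is disjoint from its push-off. Changing the trivialization realizes any framings with that sum. So we may choose the framings to agree with those of $F_*$. Thus $\partial W$ is $M_*$ infected by $J$ along $\eta$.

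\textbf{Claim 1.} If $\varphi\colon\pi_1W\to Q$ is a homomorphism to a finite $2$-group, then its restriction to $\pi_1E$ has the form $\psi\circ\theta$, where $\psi(v_n)=1$.

\textit{Proof of Claim 1.} The module $\F_2[Q]$ has a filtration by $|Q|$ copies of the trivial module. Hence
\[
b_2(W_\varphi)\leq\dim H_2(W;\F_2[Q])\leq|Q|\mu_*,
\]
and so $|\rho(\partial W,\varphi)|\leq2\mu_*$.

Every nilpotent image of a knot group is cyclic. So on $\partial W$, the map $\varphi$ is pulled back from some $\varphi_0\colon\pi_1M_*\to Q$. The signature function of the trefoil is never positive, and it equals $-2$ when $\operatorname{Re}\omega\leq0$. If $d>1$ is a power of $2$, at least half of the $d$-th roots of unity satisfy this inequality. Thus if some $\varphi_0(\eta_i)\neq1$, then (R1) and (R2) give
\[
|\rho(\partial W,\varphi)|\geq T-C_{M_*}>2\mu_*,
\]
a contradiction. So $\varphi_0$ kills all the $\eta_i$, which proves the claim.

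\textbf{Claim 2.} If $\psi\colon\Pi\to Q$ is a homomorphism to a finite $2$-group, then $\psi\circ\theta$ extends over $\pi_1W$.

\textit{Proof of Claim 2.} We induct on $|Q|$. Choose a central subgroup $Z\subset Q$ of order two. By induction there is an extension $\pi_1W\to Q/Z$. The obstruction to lifting it to $Q$ lies in $H^2(W;\F_2)$. This obstruction vanishes on $E$, where $\psi\circ\theta$ is a lift, so it vanishes by \eqref{H2}.

Let $\varphi$ be a lift. On $\pi_1E$ it differs from $\psi\circ\theta$ by a homomorphism $\delta\colon\pi_1E\to Z$. By Claim 1, $\delta$ factors through $\theta$, so it takes equal values on meridians in the same class. Hence $\delta$ extends over $H_1(W)$. Multiplying $\varphi$ by this extension proves the claim.

Together, the claims show that every homomorphism from $\Pi$ to a finite $2$-group kills $v_n$. By Lemma \ref{group}, $n\notin N$.
\end{proof}

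\section{Reduction to \textsc{alternating four-ball euler characteristic}}\label{algorithm}

Everything in this section holds in both categories.

\subsection{Basis for the algorithm.}\label{basis}
We will make a diagram alternating by adding small rings, each of which passes under the link exactly twice. The point of this choice is that all the rings together bound a punctured torus disjoint from the link, however many rings there are. This remains true after twisting, and twisting will force the rings to lie on a single surface.

We start with two preparatory lemmas. Write $-J$ for the reversed mirror image of $J$.

\begin{lemma}\label{local}
Tie a local knot $J$ in one component of $L$, and tie $-J$ in another component of the same class. The new link has a planar system if and only if $L$ does.
\end{lemma}

\begin{proof}
In a planar system for $L$, choose a properly embedded arc joining the two components. It has a neighborhood pair $(B^3,\text{unknotted arc})\times[0,1]$. Replacing the unknotted arc by an arc tied in $J$ gives a planar system for the new link.

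Conversely, apply the same operation to the new link with $-J$ in place of $J$. This produces $L$ with two local copies of the slice knot $J\#-J$, and that link is concordant to $L$.
\end{proof}

\begin{lemma}\label{makeprime}
Any diagram can be made connected and prime by crossing-increasing second Reidemeister moves, performed away from the existing crossings. The number of moves is linear in the number of crossings and components.
\end{lemma}

\begin{proof}
First use such moves to make the diagram connected, with at least two crossings. A move inside a white region adds two parallel edges to the black graph, between any two chosen vertices on the corresponding face. The same holds with the colors exchanged.

Add such a pair parallel to each bridge of each graph. Since bridges and loops are exchanged by duality, the black graph now has neither. If it has a cut vertex $v$, then two consecutive edges $vu$ and $vu'$ at $v$ lie in different blocks. Adding a pair of edges $uu'$ decreases the number of blocks. Repeat until one block remains.
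\end{proof}

Let $D$ be a connected prime oriented diagram with $\mu\geq2$ components. Fix an alternating diagram with the same projection, and call a crossing \textit{wrong} if the two diagrams differ there. We add two kinds of \textit{rings} to $D$.

\begin{itemize}
\item Around each wrong crossing, draw a small \textit{encircling ring}. It passes over the overstrand twice and under the understrand twice.

\item Form the graph whose vertices are the components and whose edges are the crossings between distinct components. Choose a spanning tree. At each crossing in the tree, choose a corner, with sides $e$ and $e'$. In that corner, outside the encircling ring if there is one, draw two disjoint \textit{connecting rings} side by side. Each is the boundary of a thin neighborhood of an arc that runs across the corner from $e$ to $e'$, so it crosses both $e$ and $e'$ twice. Its crossings are chosen in the next proof.
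\end{itemize}

The projections of the rings are disjoint simple closed curves. Let $b$ be their number.

\begin{lemma}\label{rings}
The resulting diagram is connected, prime and alternating.
\end{lemma}

\begin{proof}
At an encircled crossing, the overstrand now reads under--over--under and the understrand reads over--under--over. The ring itself alternates. Seen from outside, this tangle behaves like the opposite crossing. So the diagram is alternating once the encircling rings have been added.

Near a connecting ring, draw $e$ and $e'$ as vertical strands. They are edges of one region of an alternating diagram, so one of them has its overcrossing end at the top and the other has it at the bottom. Choose the new crossings so that both strands still alternate. The ring then passes under at two diagonally opposite crossings and over at the other two, so it alternates as well.

Connectedness is clear. Suppose that a simple closed curve $\gamma$ meets the new diagram in two points. It meets each component an even number of times, so either both points lie on one ring or both lie on $D$.

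In the first case, $D$ lies on one side of $\gamma$, and so do all the crossings. In the second case, one side of $\gamma$ meets $D$ only in part of a single edge, since $D$ is prime. Every ring misses $\gamma$ and crosses at least two different edges of $D$. So that side contains no ring, and hence no crossing.
\end{proof}

Each ring passes under $D$ at exactly two crossings, which we call its \textit{feet}. Each encircling ring determines a \textit{short arc} of the link, namely the part of the understrand between its feet. Each pair of connecting rings determines two short arcs, one on $e$ and one on $e'$, each running between the feet of the two rings.

These $b$ short arcs are disjoint, their endpoints are exactly the feet, and every component of $D$ contains at least one of them. Their complement in the link consists of $b$ \textit{long arcs}.

\begin{lemma}\label{cycle}
The graph whose vertices are the rings and whose edges are the long arcs is a single cycle. The rings can be oriented so that the two feet at the ends of every long arc have opposite signs.
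\end{lemma}

\begin{proof}
Think of each ring as an abstract arc joining its feet, and start with the $\mu$ circles of the link. Replacing a short arc by its encircling ring does not change the number of circles. Replacing the two short arcs of a pair of connecting rings by those rings joins two circles into one. The pairs form a spanning tree, so one circle remains.

The two feet of an encircling ring have opposite signs. For a connecting ring, the product of the two signs depends only on the orientations of $e$ and $e'$, so it is the same for both rings of a pair. The number of connecting rings is even. Hence the product of all $2b$ signs is $(-1)^b$, however the rings are oriented.

Reversing a ring changes the signs of both its feet. So we can orient the rings one after another around the cycle until $b-1$ long arcs have opposite signs at their ends. The product formula then gives the same for the last long arc.
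\end{proof}

\begin{lemma}\label{torus}
Orient the rings as in Lemma \ref{cycle}. For each long arc $\alpha$ choose $n_\alpha\geq1$, and twist both feet of $\alpha$ to length $2n_\alpha-1$. Twist any crossings of $D$ to any odd lengths as well, and let $L'$ be the sublink of the result obtained by deleting the rings. Then the rings, placed in $S^3\times\{0\}$, bound a smooth oriented surface in $(S^3\setminus L')\times[0,1]$ with Euler characteristic $-b$ and no closed components.
\end{lemma}

\begin{proof}
We have $\tau^{\varepsilon(2n-1)}=\tau^{-\varepsilon}\tau^{2n\varepsilon}$. So our link arises from the one in which all feet are changed to overcrossings, by inserting $n_\alpha$ full twists at each end of each long arc $\alpha$. The twists at the two ends have opposite handedness. At both ends, the strand of the ring is oriented parallel to $\alpha$. We remove these twists for one long arc at a time.

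Take a tube $U\cong D^2\times[0,1]$ around $\alpha$ that contains the two sets of twists and is thin enough to avoid everything else. Follow the orientation of $\alpha$. One ring runs through the first set of twists and leaves $U$ through its side. Further along, another ring enters through the side and runs through the second set.

Join the point of exit to the point of entry by a band that follows $\alpha$, with one long edge inside $U$ and the other outside. This is an oriented band move, since the inner edge runs forward along $\alpha$ and the outer edge runs backward. After the move, the link meets $U$ in a two-string braid. The opposite twists in this braid cancel by an isotopy supported in $U$ that fixes $\alpha$. Now undo the band move.

This gives a cobordism of the rings with two saddles, disjoint from $L'\times[0,1]$, that removes the twists at both ends of $\alpha$. Abstractly, it is a product with one tube added between the two rings.

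After all $b$ long arcs have been treated, the rings have disjoint simple projections and lie above $L'$. So they bound disjoint disks in its complement. The whole surface consists of $b$ disks joined by $b$ tubes, and has Euler characteristic $b-2b=-b$.
\end{proof}

Finally, delete from the link only the short arcs that belong to connecting rings. Call the $2(\mu-1)$ remaining arcs \textit{segments}. A segment consists of long arcs $\alpha_1,\dots,\alpha_s$, listed along the orientation and separated by short arcs of encircling rings. It meets the feet of distinct rings $R_0,\dots,R_s$, where $\alpha_i$ runs from $R_{i-1}$ to $R_i$. Here $R_0\neq R_s$, because a connecting ring has its feet on different components.

\subsection{Algorithm and its justification.}

\begin{alg}\label{alg}
\

\textit{Input:} a diagram of an oriented link $L$, a partition $\cP$, and an integer $t\geq0$.

\textit{Output:} a diagram of a link $A$ and an integer $k$.

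\smallskip
\textit{Step 1.} Take the split union of $2t+3$ copies of $(L,\cP)$, keeping the classes of different copies distinct. Let $\mu$ be the number of components, and number the classes $1,\dots,r$. For each class $\{K_0,\dots,K_s\}$, put one positive kink in each of $K_1,\dots,K_s$, and put $s$ negative kinks in $K_0$.

\smallskip
\textit{Step 2.} Apply Lemma \ref{makeprime} to get a connected prime diagram $D$, with $c$ crossings.

\smallskip
\textit{Step 3.} Add the $b$ rings of Subsection \ref{basis}, and orient them by Lemma \ref{cycle}. Put $\nu=\mu+b$ and $B=c+b+2$.

\smallskip
\textit{Step 4.} Number the segments $1,\dots,2(\mu-1)$. Twist both feet of the $i$-th long arc of the $j$-th segment to length $2iB^j-1$. Let $c'$ be the number of crossings of the result.

\smallskip
\textit{Step 5.} Put $m_j=(c'+4\nu+1)\nu^j$. Twist the crossing of every kink added to the $j$-th class to length $2m_j+1$.

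\smallskip
\textit{Step 6.} Return the resulting diagram and $k=2r-\nu$.
\end{alg}

\begin{thm}\label{algworks}
The diagram returned by Algorithm \ref{alg} is connected, prime, reduced and alternating. Its link $A$ is hyperbolic, and it satisfies (1) and (2) of Theorem \ref{reduction}.
\end{thm}

\begin{proof}
The statements about the diagram and hyperbolicity follow from Lemma \ref{rings} and Subsection \ref{diagrams}, since $A$ has $\nu\geq3$ components.

Let $L'$ be $A$ with the rings deleted. In $L'$ the moves of Step 2 can be undone, because they avoid the crossings of the kinks. So $L'$ is the split union of $2t+3$ copies of $L$ with local torus knots $\pm T(2,2m_j+1)$ tied in. These local knots come in pairs as in Lemma \ref{local}. Hence each knotted copy has a planar system if and only if $(L,\cP)$ does.

Suppose that $(L,\cP)$ has a planar system. Then so does $L'$, and its Euler characteristic is $2r-\mu$. Attach a collar containing $L'\times[0,1]$ and the surface of Lemma \ref{torus}. The result has boundary $A$ and Euler characteristic $2r-\mu-b=k$. This proves (1).

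For (2), suppose that $A$ bounds a surface $F$ with $\chi(F)\geq k-2t$. We will find a planar system for $(L,\cP)$.

\textbf{Claim 1.} All the rings lie on one component of $F$.

\textit{Proof of Claim 1.} Compute the linking number of a ring with a component of $L'$ from the crossings where the ring passes under. A foot of sign $\varepsilon$ and length $2n-1$ contributes $\varepsilon n$.

Along the $j$-th segment, the signs of the feet alternate. So this segment contributes
\begin{equation}\label{weights}
\pm B^j\,(1,1,\dots,1,-s)
\end{equation}
to the linking numbers of $R_0,\dots,R_s$ with the component that carries it. The entries sum to zero. The sum over any nonempty proper subset is nonzero, and has absolute value between $B^j$ and $bB^j$.

Suppose that the rings of some segment do not all lie on one component of $F$, and take the largest such index $j$. Let $S'$ be the component of $F$ whose boundary contains that segment. Choose a component $S\neq S'$ whose boundary contains one of its rings. Since $S$ and $S'$ are disjoint in $B^4$, we have $\lk(\partial S,\partial S')=0$.

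By \eqref{weights}, the $j$-th segment contributes at least $B^j$ to this number in absolute value, and the later segments contribute zero. Distinct rings never cross. The earlier segments and the crossings between components of $L'$ contribute at most
\[
c+b(B+\dots+B^{j-1})<B^j
\]
in absolute value. This is a contradiction. So the two rings at the ends of each long arc lie on the same component of $F$, and the claim follows from Lemma \ref{cycle}.

\textbf{Claim 2.} Each class lies on one component of $F$.

\textit{Proof of Claim 2.} Let $S$ be a component of $F$. Since $r\geq t$, we have $\chi(F)\geq-\nu$. There are at most $\nu-1$ other components, each of Euler characteristic at most $1$. So \eqref{MTineq} gives
\[
|\sigma(\partial S)|\leq1-\chi(S)\leq2\nu .
\]

Let $e_j$ be the sum of the signs of the kinks of the $j$-th class that lie on $\partial S$. Then $|e_j|<\nu$. By Step 1, $e_j=0$ exactly when $\partial S$ contains all of that class or none of it.

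Before Step 5, the sublink corresponding to $\partial S$ had signature at most $c'$ in absolute value. There are at most $2\nu$ kinks. So Subsection \ref{signatures} gives
\[
\Bigl|\sigma(\partial S)+2\sum_je_jm_j\Bigr|\leq c'+6\nu .
\]
It follows that $2\,|\sum_je_jm_j|\leq c'+8\nu$. This sum is a multiple of $c'+4\nu+1$, so it is zero, and hence $\sum_je_j\nu^j=0$. The first nonzero $e_j$ would then be divisible by $\nu$, which is impossible. So all the $e_j$ vanish, and the claim follows.

Call the $r$ classes and the set of all rings the \textit{blocks}. By the two claims, the boundary of each component of $F$ is a union of blocks. Let $F$ have $\beta$ components and total genus $g$. Then $\chi(F)=2\beta-2g-\nu$, so the inequality $\chi(F)\geq2r-\nu-2t$ reads
\[
(r+1-\beta)+g\leq t+1 .
\]

Call a block \textit{good} if it is the entire boundary of a component of genus zero. At most $2(r+1-\beta)$ blocks share a component with another block, and at most $g$ components have positive genus. So at most $2t+2$ blocks fail to be good.

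There are $2t+3$ copies of $L$, so in one of them every class is good. The corresponding components of $F$ form a planar system for this knotted copy. By Lemma \ref{local}, $(L,\cP)$ has a planar system too.
\end{proof}

\section{Algorithmic complexity}\label{complexity}

\begin{proof}[Proof of Theorem \ref{reduction}]
By Theorem \ref{algworks}, only the running time remains to be checked. Fix $t$ and the number of components of $L$, so that $\mu$ and $r$ are bounded. Let $n$ be the number of crossings of the input.

By Lemma \ref{makeprime}, $c=O(n+1)$. Since $b\leq c+2(\mu-1)$, the numbers $b$, $\nu$ and $B$ are $O(n+1)$ as well. Steps 1--3 involve only finding cut vertices, a checkerboard coloring and a spanning tree, and traversing the cycle of Lemma \ref{cycle}.

Step 4 inserts $2b$ twists of length at most $2bB^{2\mu}$, so $c'$ is polynomial in $n$. Step 5 inserts at most $2\mu$ twists of length at most $2(c'+4\nu+1)\nu^r+1$. So the output has polynomial size, and it is written down in polynomial time.
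\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $t\geq0$, and apply Algorithm \ref{alg} to the links $(L_n,\cP)$ of Proposition \ref{undec}. This computes integers $k_n$ and connected prime reduced alternating diagrams of hyperbolic links $A_n$ such that
\[
\chitop(A_n)\geq k_n\ \text{ for }n\in Y,\qquad \chitop(A_n)<k_n-2t\ \text{ for }n\in N .
\]
An algorithm for \textsc{alternating four-ball euler characteristic} would therefore give a recursive set that contains $Y$ and misses $N$. So would an algorithm that estimates $\chitop(A_n)$ with error at most $t$, by comparing its output with $k_n-t$. No such set exists.
\end{proof}

\end{document}
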